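\documentclass[10pt,letterpaper]{amsart}
\usepackage[parfill]{parskip}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[text={6.5in, 9in}, centering]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Vol}{\operatorname{Vol}}

\title[Rough vortex filaments in 3D NSE.]{Scale-invariant a priori bounds for 3D NSE and rough vortex filaments of arbitrary circulation.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is proved that the three-dimensional Navier-Stokes equations have a global suitable weak solution for every divergence free initial vorticity measure satisfying $|\omega_0|(B(x,R))\leq MR$ on all balls, however large $M$ may be. This covers vortex filaments of any circulation with corners, cusps and self-intersections, whose energy is locally infinite. The total vorticity never exceeds $C(M)$ times its initial value, so the critical decay rate for the volume of the region of intense vorticity holds with a constant \emph{independent of the energy}. The solution is regular outside a tube of radius comparable to $\sqrt t$ around the filament. A corner, or any junction of straight filaments, gives rise to a smooth self-similar solution.
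\end{abstract}

\maketitle

\section{Introduction}

This article establishes \emph{a priori} bounds, and with them global existence, for solutions of the 3D Navier-Stokes equations (3D NSE),
\begin{equation}\label{eq:NSE}
\partial_t u+(u\cdot\nabla)u+\nabla p=\Delta u,\qquad \nabla\cdot u=0,\qquad u(\cdot,0)=u_0,
\end{equation}
whose vorticity $\omega=\curl u$ is initially carried by long and arbitrarily thin filaments. We first recall how such flows enter the regularity problem.

The known \emph{a priori} bounds for 3D NSE scale like the energy, that is, like a length, whereas the conditions which imply regularity are scale-invariant. Dascaliuc and Gruji\'c \cite{DaGr} proposed that the geometry of vortex filaments bridges this gap. Their argument rests on the estimate of Constantin \cite{Co90} (see also \cite{Lions}),
\begin{equation}\label{eq:constantin}
\sup_{t>0}\|\omega(t)\|_1\leq \|\omega_0\|_1+C\|u_0\|_2^2 .
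\end{equation}
By \eqref{eq:constantin}, the set $\Lambda_t(y)=\{x:|\omega(x,t)|\geq y\}$ has volume $O(1/y)$. If the region of intense vorticity is a filament of fixed length, its diameter is therefore $O(\|\omega(t)\|_\infty^{-1/2})$, which is the scale appearing in the sparseness criterion of \cite{Gr13}. Bradshaw and Gruji\'c \cite{BG} improved the decay rate by a logarithm under structural hypotheses on the blow-up.

There is a logarithm in \eqref{eq:constantin} as well, and it works against this picture. A smooth filament of length $\ell$, circulation $\gamma$ and diameter $\delta$ has $\|\omega_0\|_1\approx\gamma\ell$, but its energy is of order $\gamma^2\ell\log(\ell/\delta)$. Thus \eqref{eq:constantin} degenerates on the very configurations it is meant to describe. In the limit $\delta=0$ the velocity is not even locally square integrable. What stays bounded is the scale-invariant Morrey norm
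\begin{equation}\label{eq:M}
M=\sup_{x\in\R^3,\;R>0}\frac{|\omega_0|(B(x,R))}{R},
\end{equation}
which plays the role of a Reynolds number. It is natural to ask whether $M$ can replace the energy, and whether a solution exists at all when only $M$ is finite.

Giga and Miyakawa \cite{GM} introduced this class of data and obtained global solutions for \emph{small} $M$; see also \cite{KY}. For filaments of large circulation the available results need symmetry or smoothness. Parallel straight filaments fall under the planar theory \cite{GMO}. Circular filaments are treated in \cite{FS,GS}, and helical flows in \cite{GH1,GH2}. Without symmetry, Bedrossian, Germain and Harrop-Griffiths \cite{BGH} constructed solutions near the straight Oseen vortex and, for a short time, solutions issuing from a smooth closed curve without self-intersections. Their method perturbs the Oseen vortex, so it needs the curve to look straight at small scales. The general large data theories do not reach filaments: those of \cite{LR,BT20,FL} require $u_0\in L^2_{loc}$, and that of \cite{AB} requires $u_0\in\dot B^{-1+3/q}_{q,\infty}$ with $q<\infty$. To our knowledge, no suitable weak solution was known to exist even for a polygonal filament of large circulation.

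We remove the smallness condition on $M$. Let
\begin{equation}\label{eq:phi}
\phi(x)=\phi_{x_0,R}(x)=\frac{R^2}{R^2+|x-x_0|^2}.
\end{equation}
For every divergence free measure $\omega_0$ with $M<\infty$ we construct a global suitable weak solution satisfying
\begin{equation}\label{eq:intro}
\int|\omega(x,t)|\,\phi\,dx\leq C(M)\int\phi\,d|\omega_0|\qquad\mbox{for all }x_0\in\R^3\mbox{ and }R\geq\sqrt t .
\end{equation}
The same bound holds, up to the first singular time, for the Leray solutions considered in \cite{BG}, with no structural hypothesis. Letting $R\to\infty$ gives a form of \eqref{eq:constantin} from which the energy has disappeared,
\[
\sup_{t>0}\|\omega(t)\|_1\leq C(M)\,\|\omega_0\|_1 .
\]
We also show that the solution is regular, and $t|\omega|$ is small, outside a tube of radius comparable to $\sqrt t$ around $\supp\omega_0$. When $\omega_0$ is carried by finitely many rays with a common endpoint, the solution can be taken smooth and self-similar. Its region of intense vorticity then lies within a constant multiple of $\|\omega(t)\|_\infty^{-1/2}$ from the rays, as the picture above predicts. Large self-similar solutions were first constructed by Jia and \v Sver\'ak \cite{JS}, for data which are locally square integrable. The planar problem, where the energy also diverges logarithmically, was solved in \cite{AGKR,GLX}.

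The mechanism is as follows. A filament stores the same energy per unit length, about $M^2$, at every dyadic scale. At time $t$ we regard the scales far above $\sqrt t$ as frozen and subtract them. The remainder $v$ receives the energy of one further scale each time $\sqrt t$ doubles, and there are infinitely many such steps before any positive time. We have to show that this energy does not accumulate. Suppose $v$ has energy $N\gg1$ per unit length. By Duhamel's formula, it cannot have moved most of that energy to scales beyond $N^{2/5}\sqrt t$. Viscosity therefore removes at least $N\cdot N^{-4/5}=N^{1/5}$ per step, which exceeds the supply once $N\gg M^{10}$. No stability property of the filament is involved.

Several of the tools are borrowed. The lower bound on the dissipation is a localized version of Schonbek's Fourier splitting \cite{Sch}, used here as $t\to0$. The subtraction of a smooth background goes back to Calder\'on \cite{Ca}. The energy estimate with the weight \eqref{eq:phi} follows Fern\'andez-Dalgo and Lemari\'e-Rieusset \cite{FL}. Self-similar solutions are reached through discretely self-similar solutions of a scale-invariant regularization, in the spirit of \cite{BT17,CW}.

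We stress that \eqref{eq:intro} is not a regularity criterion. It gives scale-invariant control only at scales $R\geq\sqrt t$, and we do not exclude singularities inside the tube except in the self-similar case.

Section \ref{sec:prelim} introduces the class of data and proves the main lemma, which exhibits a family of convex sets preserved by the flow. Section \ref{sec:main} states and proves the theorems.

\section{Preliminaries and Invariant Sets}\label{sec:prelim}

Throughout, $\phi$ is the weight \eqref{eq:phi}, $L^q(\phi)=L^q(\R^3,\phi\,dx)$, and $\|\cdot\|_\phi$ is the norm of $L^2(\phi)$. In this section $a\lesssim b$ means $a\leq Cb$, where $C$ depends at most on a Lebesgue exponent. We write $\PP$ for the Leray projector and $\mathcal R_i$ for the Riesz transforms, and we use the convention $\Div(a\otimes b)=(a\cdot\nabla)b$ for divergence free $a$.

The weight increases with $R$, is at least $1/2$ on $B(x_0,R)$, and satisfies
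\begin{equation}\label{eq:phifacts}
|\nabla\phi|\leq\frac{2\phi^{3/2}}{R},\qquad|\Delta\phi|\lesssim\frac{\phi}{R^2},\qquad|\phi(y)-\phi(x)|\leq\phi(x)\Big(\frac{|x-y|}{R}+\frac{|x-y|^2}{R^2}\Big).
\end{equation}
Both $\phi$ and $\phi^{6/5}$ are Muckenhoupt $A_1$ weights, with constants independent of $x_0$ and $R$. This has the following standard consequences.

\begin{lemma}\label{lemma:weights}(cf. Chapter V of \cite{St93}) Let $\theta\in\{1,6/5\}$. The following hold uniformly in $x_0$ and $R$.
\begin{itemize}
\item[a.] If $|k|\leq k^*$, where $k^*$ is radial, non-increasing and integrable, then $\|k*f\|_{L^q(\phi^\theta)}\lesssim\|k^*\|_1\|f\|_{L^q(\phi^\theta)}$ for $1\leq q\leq\infty$. When $q=1$, $f$ may be a measure.
\item[b.] The operators $\mathcal R_i\mathcal R_j$ are bounded on $L^q(\phi^\theta)$ for $1<q<\infty$.
\end{itemize}
\end{lemma}

Part a. applies to the heat kernel and its derivatives. It also applies to $e^{r^2\Delta}\PP\Div$, whose kernel is bounded (cf. \cite{LR}) by a multiple of
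\[
k_r(x)=(r+|x|)^{-4},\qquad\|k_r\|_1\lesssim r^{-1}.
\]
Writing $f-e^{r^2\Delta}f=-\int_0^{r^2}\Div e^{s\Delta}\nabla f\,ds$, we also obtain
\begin{equation}\label{eq:poincare}
\|f-e^{r^2\Delta}f\|_\phi\lesssim r\|\nabla f\|_\phi .
\end{equation}

Our condition on the data says that each dyadic scale, taken separately, carries a bounded energy per unit length. It describes a critical Besov-Morrey space of the kind studied in \cite{KY}.

\begin{definition}\label{def:admissible}
Let $A\geq1$, let $u_0$ be a divergence free tempered distribution, and set $U(t)=e^{t\Delta}u_0$. We call $u_0$ \emph{admissible with constant $A$} if $\|U(t)\|_\infty\leq At^{-1/2}$ for all $t>0$ and
\[
m=m(x_0,R):=A^{-2}\sup_{t>0}\,t^2\|\Delta U(t)\|_\phi^2\leq R\qquad\mbox{for all }x_0\in\R^3,\ R>0 .
\]
\end{definition}

If $m$ vanishes for one pair $(x_0,R)$, then $u_0=0$. We exclude this trivial case.

\begin{lemma}\label{lemma:linear}
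If $u_0$ is admissible with constant $A$, then, for $2<q<\infty$ and $0<t<s$,
\[
\|U(t)\|_{L^q(\phi)}\lesssim Am^{1/q}t^{1/q-1/2},\qquad\|\nabla U(t)\|_\phi\lesssim A\Big(\frac mt\Big)^{1/2},\qquad\|U(t)-U(s)\|_\phi\leq Am^{1/2}\log\frac st .
\]
\end{lemma}

\begin{proof}
The semigroup property gives $\|\Delta U(t)\|_\infty\lesssim At^{-3/2}$ and $\|\nabla\Delta U(t)\|_\phi\lesssim Am^{1/2}t^{-3/2}$. By interpolation, $\|\Delta U(t)\|_{L^q(\phi)}\lesssim Am^{1/q}t^{1/q-3/2}$. All three claims now follow from $U(t)=-\int_t^\infty\Delta U(s)\,ds$.
\end{proof}

\begin{lemma}\label{lemma:measures}
Let $\omega_0$ be a divergence free $\R^3$-valued measure for which the number $M$ in \eqref{eq:M} is finite, and let $u_0$ be given by the Biot-Savart law. Then $u_0$ is admissible with constant $A=C(1+M)$, and
\[
m(x_0,R)\lesssim\mu(x_0,R):=\int\phi\,d|\omega_0|\lesssim M\min\Big\{R,\frac{R^2}{\dist(x_0,\supp\omega_0)}\Big\}.
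\]
Moreover, $U(t)\to u_0$ in $L^q_{loc}$ as $t\to0$, for $1\leq q<2$.
\end{lemma}

\begin{proof}
Summing \eqref{eq:M} over dyadic annuli shows that the Biot-Savart integral converges in $L^1_{loc}$. It also gives the bound on $\mu$, and
\[
|U(x,t)|\lesssim\int(\sqrt t+|x-y|)^{-2}\,d|\omega_0|(y)\lesssim Mt^{-1/2}.
\]
Hence $\|\Delta U(t)\|_\infty\lesssim Mt^{-3/2}$. Since $\Delta U(t)=-\curl e^{t\Delta}\omega_0$, we also have $\|\Delta U(t)\|_{L^1(\phi)}\lesssim\mu t^{-1/2}$. Consequently,
\[
\|\Delta U(t)\|_{L^q(\phi)}\lesssim M^{1-1/q}\mu^{1/q}t^{1/q-3/2}.
\]
For $q=2$ this reads $t^2\|\Delta U(t)\|_\phi^2\lesssim M\mu\lesssim M^2R$. For $q<2$ the right hand side is integrable at $t=0$, which gives the last claim.
\end{proof}

\begin{remark}\label{remark:examples}
A closed rectifiable curve with unit tangent $\xi$ and circulation $\gamma$ defines the divergence free measure $\gamma\,\xi\,ds$. Lemma \ref{lemma:measures} applies as soon as the length of the curve inside every ball is at most a fixed multiple of the radius. This is so for chord-arc curves and for all piecewise $C^1$ curves, whatever their corners, cusps or crossings. Finite sums of such measures are allowed, and mollification does not increase $M$. Every divergence free velocity with $\sup_{x,R}R^{-1}\int_{B(x,R)}|u_0|^2<\infty$ is admissible as well.
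\end{remark}

From now on $u_0$ is admissible with constant $A$. We use a scale-invariant form of Leray's regularization,
\begin{equation}\label{eq:reg}
\partial_tu-\Delta u+\PP\Div(Ju\otimes u)=0,\qquad J=J(t)=e^{\epsilon t\Delta},\qquad0\leq\epsilon\leq1 .
\end{equation}
The choice $\epsilon=0$ is 3D NSE. Let $Y$ be the translation invariant Banach space with norm $\|f\|_Y=\sup_{x_0}\|f\|_{\phi_{x_0,1}}$. Lemma \ref{lemma:linear} with $q=8/3$ and H\"older's inequality give $\int_{B(x_0,R)}|U(t)|^2\lesssim A^2R^{3/2}t^{-1/4}$, and therefore
\begin{equation}\label{eq:UY}
\|U(t)\|_Y^2\lesssim A^2t^{-1/4}.
\end{equation}

By a \emph{regular solution} on $[t_0,T)$, where $t_0>0$, we mean a divergence free solution of the Duhamel form of \eqref{eq:reg} for which $\|u(t)\|_Y+\|Ju(t)\|_\infty$ is bounded on compact subintervals. If $\epsilon>0$, then $J$ maps $Y$ into $L^\infty$. The contraction principle then produces a unique regular solution from each divergence free $u(t_0)\in Y$, and it can be continued as long as $\|u(t)\|_Y$ stays bounded.

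For any regular solution, the tensor $Ju\otimes u$ and the pressure $p=\mathcal R_i\mathcal R_j(Ju_i\,u_j)$ are bounded in $L^2(\phi)$, locally in time. The energy theory of the linear heat equation therefore shows that $u\in C_tL^2(\phi)$ and $\nabla u\in L^2_tL^2(\phi)$, and it justifies the energy identities used below.

We now fix
\[
N=N_0A^{10},
\]
where the absolute constant $N_0$ will be enlarged finitely many times. Given a regular solution, we put
\[
V(t)=U(N^2t),\qquad v=u-V,\qquad E(t)=\|v(t)\|_\phi^2,\qquad D(t)=\|\nabla v(t)\|_\phi^2 .
\]
Like $m$, the quantities $E$ and $D$ depend on $(x_0,R)$. Since $\partial_tV=N^2\Delta V$,
\begin{equation}\label{eq:v}
\partial_tv-\Delta v=f:=-(N^2-1)\Delta V-\PP\Div G-\PP\Div(Jv\otimes v),
\end{equation}
where $G=Jv\otimes V+JV\otimes v+JV\otimes V$. Recall that $\|V(t)\|_\infty\leq A/(N\sqrt t)$. Using Lemma \ref{lemma:linear} with $q=4$, we see that, whenever $E(t)\leq3Nm$,
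\begin{equation}\label{eq:G}
\|Jv\otimes V\|_\phi+\|JV\otimes v\|_\phi+\|JV\otimes V\|_\phi\lesssim\frac{AE^{1/2}+A^2m^{1/2}}{N\sqrt t}\lesssim\Big(\frac mt\Big)^{1/2}.
\end{equation}

The first of our two estimates bounds the supply of energy to $v$.

\begin{lemma}\label{lemma:energy}
There is an absolute constant $C_0\geq1$ with the following property. Fix $(x_0,R)$. At almost every time at which $E\leq3Nm$,
\begin{equation}\label{eq:crude}
E'+D\leq m\Big(\frac{N^{3/4}}t+\frac{C_0N^3}{R^2}\Big).
\end{equation}
If, in addition, $t\leq N^{-4}R^2$, then, with $r^2=N^2t/2$,
\begin{equation}\label{eq:fine}
E'+D\lesssim\frac At\Big(m+m^{1/2}\|e^{r^2\Delta}v\|_\phi\Big).
\end{equation}
\end{lemma}

\begin{proof}
Testing \eqref{eq:v} with $2v\phi$ gives
\begin{align*}
E'+2D={}&\int|v|^2\Delta\phi+\int\big(|v|^2Ju+2pv\big)\cdot\nabla\phi\\
&+2\int(Ju\otimes V):\nabla(v\phi)-2(N^2-1)\int\Delta V\cdot v\,\phi .
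\end{align*}
Split $p=p_1+p_2$, where $p_1$ is generated by $Jv\otimes v$ and $p_2$ by $G$. Set $Z=\|\phi^{1/2}v\|_6$, so that $Z\lesssim D^{1/2}+E^{1/2}/R$ by the Sobolev inequality. Lemma \ref{lemma:weights} with $\theta=6/5$ and interpolation yield
\[
\|\phi\,p_1\|_{6/5}\lesssim\|\phi\,Jv\otimes v\|_{6/5}\lesssim\|\phi^{1/2}v\|_{12/5}^2\leq E^{3/4}Z^{1/2}.
\]
By \eqref{eq:phifacts}, the cubic terms therefore satisfy
\[
\int\big(|v|^2|Jv|+|p_1||v|\big)|\nabla\phi|\lesssim R^{-1}E^{3/4}Z^{3/2}.
\]
By \eqref{eq:G}, the terms containing $|v|^2JV$, $p_2$ and $Ju\otimes V$ are bounded by a multiple of $(m/t)^{1/2}(D^{1/2}+E^{1/2}/R)$. Young's inequality, together with $E\leq3Nm$ and $m\leq R$, leads to
\begin{equation}\label{eq:raw}
E'+D\lesssim\frac E{R^2}+\frac{E^3}{R^4}+\frac mt+I\lesssim\frac{N^3m}{R^2}+\frac mt+I,\qquad I=N^2\Big|\int\Delta V\cdot v\,\phi\Big| .
\end{equation}
By the definition of $m$, we have $N^2\|\Delta V\|_\phi\leq Am^{1/2}/t$. Thus $I\lesssim AN^{1/2}m/t\leq N^{3/5}m/t$, and \eqref{eq:crude} follows for large $N_0$.

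Now let $t\leq N^{-4}R^2$. Then $N^3m/R^2\leq m/t$ and $r/R\leq1/N$. Since $\Delta V=e^{r^2\Delta}\Delta U(r^2)$,
\[
I=N^2\Big|\int\Delta U(r^2)\cdot e^{r^2\Delta}(\phi v)\Big| .
\]
The last inequality in \eqref{eq:phifacts} shows that $|e^{r^2\Delta}(\phi v)-\phi\,e^{r^2\Delta}v|\leq\phi\,(k^**|v|)$, where $k^*$ is a Gaussian with $\|k^*\|_1\lesssim r/R$. Hence
\[
I\lesssim\frac{Am^{1/2}}t\Big(\|e^{r^2\Delta}v\|_\phi+\frac{E^{1/2}}N\Big),
\]
and \eqref{eq:fine} follows from \eqref{eq:raw}.
\end{proof}

The second estimate limits the rate at which $v$ can acquire low frequencies. Set
\[
\tau_*=\frac1{2C_0N^2},\qquad\beta(\sigma)=A\log(1+N^2\sigma)+\sigma^{1/2}+N\sigma+N^{3/2}\sigma^{5/4}.
\]
For large $N_0$ we have $N^{-4}<\tau_*$.

\begin{lemma}\label{lemma:low}
There is an absolute constant $C_1\geq1$ with the following property. Suppose that, at some time $s$, we have $E(s)\leq3Nm$ for all pairs $(x_0,R)$ with $s\leq\tau_*R^2$. Then, for all such pairs and all $\rho\geq r>0$,
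\[
\|e^{\rho^2\Delta}f(s)\|_\phi\leq C_1m^{1/2}\,\frac{\partial}{\partial s}\Big[\beta\Big(\frac s{r^2}\Big)\Big].
\]
\end{lemma}

\begin{proof}
For the first two terms of $f$, Definition \ref{def:admissible} and \eqref{eq:G} give
\[
N^2\|e^{\rho^2\Delta}\Delta V(s)\|_\phi\leq\frac{AN^2m^{1/2}}{r^2+N^2s},\qquad\|e^{\rho^2\Delta}\PP\Div G(s)\|_\phi\lesssim\frac{m^{1/2}}{r\sqrt s}.
\]
For the third, note that $2|Jv\otimes v|\leq J|v|^2+|v|^2$ and $k_\rho\leq k_r$. It is therefore enough to estimate $H=k_r*|v(s)|^2$.

Given any ball $B(y,\ell)$, we apply the hypothesis with center $y$ and radius $\max\{\ell,(s/\tau_*)^{1/2}\}$. As $m$ never exceeds the radius, this gives
\[
\int_{B(y,\ell)}|v(s)|^2\lesssim N(\ell+N\sqrt s).
\]
Summing over $\ell=2^jr$, $j\geq0$, we find that $\|H\|_\infty\lesssim Nr^{-3}+N^2s^{1/2}r^{-4}$. On the other hand, Lemma \ref{lemma:weights} gives $\|H\|_{L^1(\phi)}\lesssim Nm/r$. It follows that
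\[
\|H\|_\phi\leq\|H\|_\infty^{1/2}\|H\|_{L^1(\phi)}^{1/2}\lesssim m^{1/2}\Big(\frac N{r^2}+\frac{N^{3/2}s^{1/4}}{r^{5/2}}\Big).
\]
Up to absolute constants and the factor $m^{1/2}$, the four bounds obtained are the $s$-derivatives of the four terms of $\beta(s/r^2)$.
\end{proof}

These two estimates dictate the definition of the invariant sets. For $0\leq\tau\leq\tau_*$ let
\[
\Phi(\tau)=N+N^{3/4}\log_+(N^4\tau)+C_0N^3\tau .
\]
The function $\Phi$ is increasing, and $N\leq\Phi\leq2N$ for large $N_0$.

\begin{definition}\label{def:K}
For $t>0$, $\K(t)$ is the set of divergence free fields $v$ which satisfy, for all $x_0\in\R^3$,
\begin{itemize}
\item[i.] $\|v\|_\phi^2\leq m\,\Phi(t/R^2)$ whenever $t\leq\tau_*R^2$,
\item[ii.] $\|e^{r^2\Delta}v\|_\phi\leq C_1m^{1/2}\beta(t/r^2)$ whenever $t\leq N^{-4}R^2$ and $r>0$.
\end{itemize}
\end{definition}

Each $\K(t)$ contains $0$ and is a closed, bounded, convex subset of $L^2(\phi_{0,1})$. Two ranges of radii appear in the definition, and both are needed. For $R\geq N^2\sqrt t$, the energy flux through the weight is negligible compared with the dissipation. The bound for the smaller radii, down to $R\approx N\sqrt t$, is what limits the concentration of energy in Lemma \ref{lemma:low}.

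We can now state the main lemma.

\begin{lemma}\label{lemma:main}
Let $u$ be a regular solution on $[t_0,T)$. If $v(t_0)\in\K(t_0)$, then $v(t)\in\K(t)$ for all $t\in[t_0,T)$.
\end{lemma}

\begin{proof}
By induction it suffices to consider $t_0\leq t\leq2t_0$, and all times below lie in this range.

\emph{(Step 1: a provisional bound.)} Fix $(x_0,R)$ and let $t\leq\tau_*R^2$. We know that $E(t_0)\leq2Nm$. As long as $E\leq3Nm$, we may integrate \eqref{eq:crude} to get
\[
E(t)\leq2Nm+N^{3/4}m+\tfrac12Nm<3Nm .
\]
By continuity, $E(t)\leq3Nm$ whenever $t\leq\tau_*R^2$. This holds for every pair $(x_0,R)$, so Lemmas \ref{lemma:energy} and \ref{lemma:low} are available at all the times considered.

\emph{(Step 2: condition ii.)} Let $t\leq N^{-4}R^2$. By \eqref{eq:v},
\[
e^{r^2\Delta}v(t)=e^{(r^2+t-t_0)\Delta}v(t_0)+\int_{t_0}^te^{(r^2+t-s)\Delta}f(s)\,ds .
\]
Since $\beta$ is increasing, the norm of the first term is at most $C_1m^{1/2}\beta(t_0/r^2)$. By Lemma \ref{lemma:low}, the norm of the second is at most $C_1m^{1/2}(\beta(t/r^2)-\beta(t_0/r^2))$. This proves ii.

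\emph{(Step 3: dissipation exceeds supply.)} We continue to assume $t\leq N^{-4}R^2$, and we use ii. for two values of $r$.

First take $r^2=N^2t/2$. Then $\beta(t/r^2)\lesssim A$, and \eqref{eq:fine} becomes
\begin{equation}\label{eq:supply}
E'+D\lesssim A^2\,\frac mt .
\end{equation}
Next take $r^2=\kappa N^{4/5}t$ with $\kappa=(4C_1)^{4/5}$. For large $N_0$,
\[
C_1\beta(t/r^2)\leq C_1\big(A\log(1+N^2)+1+N^{1/5}\big)+\tfrac14N^{1/2}\leq\tfrac12N^{1/2}.
\]
If $E(t)\geq Nm$, it follows that $\|v-e^{r^2\Delta}v\|_\phi\geq\frac12(Nm)^{1/2}$. Then \eqref{eq:poincare} gives
\begin{equation}\label{eq:dissipation}
D\gtrsim\frac{Nm}{r^2}\gtrsim N^{1/5}\,\frac mt=N_0^{1/5}A^2\,\frac mt .
\end{equation}
The implicit constants in \eqref{eq:supply} and \eqref{eq:dissipation} do not depend on $N_0$. For large $N_0$ we conclude that $E'<0$ at almost every time at which $E\geq Nm$. Therefore,
\[
E(t)\leq\max\{Nm,E(t_0)\}\leq m\,\Phi(t/R^2)\qquad\mbox{for }t\leq N^{-4}R^2 .
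\]

\emph{(Step 4: the remaining radii.)} For $N^{-4}R^2<t\leq\tau_*R^2$, the right hand side of \eqref{eq:crude} is exactly the time derivative of $m\,\Phi(t/R^2)$. Condition i. holds at the time $\max\{t_0,N^{-4}R^2\}$, by hypothesis or by Step 3. Integrating from that time completes the proof of i.
\end{proof}

\section{Main Results}\label{sec:main}

In this section implicit constants may depend on $A$. A pair $(u,p)$ is a \emph{suitable weak solution} in an open set if, locally, $u\in L^\infty_tL^2_x\cap L^2_tH^1_x$ and $p\in L^{3/2}$, and if \eqref{eq:NSE} and the inequality
\[
\partial_t|u|^2+\Div\big((|u|^2+2p)u\big)-\Delta|u|^2+2|\nabla u|^2\leq0
\]
hold in the sense of distributions. A point is \emph{regular} if $u$ is bounded near it, and $u$ is then smooth in $x$ near that point. We use three known facts about such solutions.
\begin{itemize}
\item[(F1)] There is $\epsilon_*>0$ such that, if $\iint(|u|^3+|p|^{3/2})\leq\epsilon_*$ over $B(x_0,1/2)\times(3/4,1)$, then each $\nabla^ku$ is continuous and bounded by an absolute constant $C_k$ on $B(x_0,1/4)\times[15/16,1]$ (cf. \cite{CKN,Lin,NRS}).
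\item[(F2)] The singular set has zero one-dimensional parabolic Hausdorff measure \cite{CKN}.
\item[(F3)] A sequence of suitable weak solutions which is locally bounded in the spaces above has a subsequence whose velocities converge in $L^3_{loc}$ to a suitable weak solution. Near a regular point of the limit, all but finitely many of its terms are uniformly bounded (cf. \cite{Lin,RS}).
\end{itemize}

There are three theorems. The first gives existence for all admissible data, the second describes the vorticity, and the third treats homogeneous data.

\begin{theorem}\label{thrm:existence}
Let $u_0$ be admissible with constant $A$, and let $U(t)=e^{t\Delta}u_0$. There exists a suitable weak solution $(u,p)$ on $\R^3\times(0,\infty)$, weakly continuous in $t>0$ with values in $L^2_{loc}$, with the following properties.
\begin{itemize}
\item[(i)] For all $t>0$, $x_0\in\R^3$ and $R\geq\sqrt t$,
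\begin{equation}\label{eq:main}
\|u(t)-U(t)\|_\phi^2+\int_{t/2}^t\|\nabla u(s)\|_\phi^2\,ds\leq C(A)\,m(x_0,R)\leq C(A)\,R .
\end{equation}
\item[(ii)] We have $u\in L^2_{loc}(\R^3\times[0,\infty))$, $p=\mathcal R_i\mathcal R_j(u_iu_j)$, and
\begin{equation}\label{eq:mild}
u(t)=U(t)-\int_0^te^{(t-s)\Delta}\PP\Div(u\otimes u)(s)\,ds .
\end{equation}
Moreover, $u(t)-U(t)\to0$ in $L^q_{loc}$ as $t\to0$, for $1\leq q<2$.
\end{itemize}
\end{theorem}

\begin{proof}
\emph{(Step 1: uniform bounds.)} Let $u$ be a regular solution with $v(t_0)\in\K(t_0)$. By Lemma \ref{lemma:main}, we may use condition i. with $R=\max\{1,(t/\tau_*)^{1/2}\}$. Together with \eqref{eq:UY}, it gives
\begin{equation}\label{eq:uY}
\|u(t)\|_Y^2\lesssim t^{-1/4}+t^{1/2}.
\end{equation}
In particular, $u$ is global if $\epsilon>0$.

Let $2t_0\leq t\leq\tau_*R^2$. Condition i. and the integral of \eqref{eq:crude} over $[t/2,t]$ yield
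\[
E(t)+\int_{t/2}^tD\,ds\leq3Nm .
\]
Combined with the bounds on $U-V$ and $\nabla V$ from Lemma \ref{lemma:linear}, this is \eqref{eq:main} for $R\geq(t/\tau_*)^{1/2}$. Replacing $R$ by $\tau_*^{-1/2}R$ changes $\phi$, and hence $m$, by a factor between $1$ and $\tau_*^{-1}$. Thus \eqref{eq:main} holds for all $R\geq\sqrt t$.

We record a consequence of \eqref{eq:main} for the weights with $R=1$. Put $w=u-U$. On each cube $Q$ of the unit lattice, $\phi$ is comparable to a constant, and
\[
\int_Q|w|^{10/3}\lesssim\|w\|_{L^2(Q)}^{4/3}\|w\|_{H^1(Q)}^2 .
\]
The factor $\|w\|_{L^2(Q)}$ is bounded uniformly in $Q$ for $1/2\leq t\leq1$. We sum over $Q$, treat $U$ by Lemma \ref{lemma:linear}, and treat $p$ by Lemma \ref{lemma:weights}. The result is
\begin{equation}\label{eq:tenthirds}
\int_{1/2}^1\int\big(|u|^{10/3}+|p|^{5/3}\big)\,\phi_{x_0,1}\,dx\,dt\lesssim m(x_0,1),
\end{equation}
provided that $t_0\leq1/4$. The Navier-Stokes scaling preserves \eqref{eq:reg} and the constant $A$, so a corresponding bound holds on every interval $[t/2,t]$ with $t\geq4t_0$. None of these bounds depends on $\epsilon$ or $t_0$.

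\emph{(Step 2: the limit.)} Let $\epsilon_n,t_n\downarrow0$. Let $u_n$ be any regular solutions of \eqref{eq:reg} on $[t_n,\infty)$ with $\epsilon=\epsilon_n$ and $v_n(t_n)\in\K(t_n)$. Such solutions exist, since we may take $v_n(t_n)=0$.

On compact subsets of $\R^3\times(0,\infty)$, Step 1 bounds $u_n$ in $L^\infty_tL^2_x\cap L^2_tH^1_x$, $p_n$ in $L^{5/3}$, and hence $\partial_tu_n$ in $L^{5/3}_tW^{-1,5/3}_x$. By the Aubin-Lions and Arzel\`a-Ascoli theorems, a subsequence converges to a field $u$, strongly in $L^3_{loc}$ and weakly in $L^2_{loc}$ at each positive time. The limit is weakly continuous in time. In view of \eqref{eq:uY}, the fields $J_nu_n$ also converge to $u$ in $L^3_{loc}$.

By \eqref{eq:tenthirds}, $J_nu_n\otimes u_n\rightharpoonup u\otimes u$ in $L^{5/3}_tL^{5/3}(\phi)$, locally in time. Thus $p_n\rightharpoonup p=\mathcal R_i\mathcal R_j(u_iu_j)$ in the same space. We may now pass to the limit in \eqref{eq:reg} and in the identity
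\[
\partial_t|u_n|^2+\Div\big(|u_n|^2J_nu_n+2p_nu_n\big)-\Delta|u_n|^2+2|\nabla u_n|^2=0 .
\]
By lower semicontinuity, $(u,p)$ is suitable and satisfies \eqref{eq:main} and \eqref{eq:uY}. The latter bound shows that $u\in L^2_{loc}(\R^3\times[0,\infty))$.

\emph{(Step 3: the initial datum.)} The linear term in Duhamel's formula for $u_n$ is
\[
e^{(t-t_n)\Delta}u_n(t_n)=U\big(t+(N^2-1)t_n\big)+e^{(t-t_n)\Delta}v_n(t_n).
\]
It converges to $U(t)$, by condition ii. and the fact that $\beta(0)=0$.

We pair the nonlinear term with a field $\psi\in C_0^\infty$. For $0\leq s\leq t$ we have $|\nabla e^{(t-s)\Delta}\PP\psi|\leq C_{\psi,t}(1+|x|)^{-4}$. By \eqref{eq:uY}, small $s$ and large $|x|$ therefore contribute uniformly little. Local convergence suffices for the rest, and \eqref{eq:mild} follows.

Finally, \eqref{eq:mild} and \eqref{eq:uY} give, for $t\leq1$,
\[
\|u(t)-U(t)\|_{L^1(\phi_{x_0,1})}\lesssim\int_0^t(t-s)^{-1/2}s^{-1/4}\,ds\lesssim t^{1/4}.
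\]
Interpolation with \eqref{eq:main} completes the proof.
\end{proof}

In the next theorem $\omega(t)$ is a locally finite measure for every $t$, and a function for almost every $t$. We write $\|\cdot\|_1$ for the total variation. The second alternative is the setting of \cite{BG}; there $M$ is automatically finite, because $M\leq C\|\omega_0\|_{3/2}$.

\begin{theorem}\label{thrm:vorticity}
Let $\omega_0$ be a divergence free measure with $M<\infty$, and let $u_0$ and $A$ be as in Lemma \ref{lemma:measures}. Suppose that either
\begin{itemize}
\item[(a)] $u$ is a solution with the properties stated in Theorem \ref{thrm:existence}, and $T=\infty$; or
\item[(b)] $u_0\in L^2$, $\omega_0\in L^1\cap L^2$, $u$ is a Leray solution, and $T$ is its first singular time.
\end{itemize}
Then $u(t)\to u_0$ in $L^q_{loc}$ as $t\to0$ for $1\leq q<2$, and the following hold for $0<t<T$.
\begin{itemize}
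\item[(i)] For all $x_0\in\R^3$ and $R\geq\sqrt t$,
\begin{equation}\label{eq:vort}
\int\phi\,d|\omega(t)|+\|u(t)-U(t)\|_\phi^2+\int_{t/2}^t\|\nabla u(s)\|_\phi^2\,ds\leq C(M)\int\phi\,d|\omega_0| .
\end{equation}
In particular, $|\omega(t)|(B(x_0,R))\leq C(M)R$. If $\omega_0$ is a finite measure, then $u(t)\in L^2(\R^3)$ and
\[
\|\omega(t)\|_1\leq C(M)\|\omega_0\|_1 .
\]
Consequently, $\Vol(\Lambda_t(y))\leq C(M)\|\omega_0\|_1/y$ for all $y>0$ and almost every $t$.
\item[(ii)] For every $\eta>0$ there is $K=K(M,\eta)$ such that each point $(x,t)$ with $\dist(x,\supp\omega_0)>K\sqrt t$ is regular and satisfies
\[
\sqrt t\,|u(x,t)|+t\,|\nabla u(x,t)|\leq\eta .
\]
\end{itemize}
\end{theorem}

\begin{proof}
We first check that \eqref{eq:main} holds in case (b) as well. By the classical theory of $H^1$ solutions, $u$ satisfies \eqref{eq:mild}, it is a regular solution with $\epsilon=0$ on each $[t_0,T)$, and
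\[
\delta(t_0):=\sup_{s\leq t_0}\sqrt s\,\|u(s)\|_\infty\to0\qquad\mbox{as }t_0\to0 .
\]
Insert $u\otimes u=u\otimes v+v\otimes V+V\otimes V$ in \eqref{eq:mild}. By Lemmas \ref{lemma:weights} and \ref{lemma:linear}, the finite quantity $X=\sup_{s\leq t_0}\|v(s)\|_\phi$ satisfies
\[
X\leq2Am^{1/2}\log N+C\Big(\delta(t_0)+\frac AN\Big)X+\frac{CA^2m^{1/2}}N,
\]
where $C$ is absolute. For large $N_0$ and small $t_0$, it follows that $E\leq Nm$ on $(0,t_0]$ for every pair $(x_0,R)$. As $v(0)=0$, integrating Lemma \ref{lemma:low} over $(0,t_0)$ gives condition ii. at time $t_0$. Thus $v(t_0)\in\K(t_0)$ for all small $t_0$, and Step 1 of the previous proof gives \eqref{eq:main}.

From here on the two cases are treated together. The convergence to $u_0$, and the bounds on the last two terms on the left of \eqref{eq:vort}, follow from Lemma \ref{lemma:measures}. By scaling it suffices to consider $t=1$.

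\emph{(Part (i).)} Fix $x_0$ and $R\geq1$, and let $\mu=\int\phi\,d|\omega_0|$. The normalized norms
\[
[g]_q=\mu^{-1/q}\|g\|_{L^q(\phi)}
\]
obey H\"older's inequality and Lemma \ref{lemma:weights}. With $w=u-U$, we know that, for $0<s\leq1$,
\[
[w(s)]_2\lesssim1,\qquad[\curl U(s)]_1\lesssim1,\qquad[U(s)]_q\lesssim s^{1/q-1/2}\quad(2<q\leq\infty).
\]
There is no such bound on $[U(s)]_2$. For this reason we reach the exponent $1$ by way of the exponent $4/3$, first for $w$ and then for $\omega$.

By H\"older's inequality, $[w\otimes w]_1\lesssim1$ and $[U\otimes w]_{4/3}+[U\otimes U]_{4/3}\lesssim s^{-1/4}$. Hence \eqref{eq:mild} gives $w=w_1+w_2$, where $[w_1(s)]_1\lesssim s^{1/2}$ and $[w_2(s)]_{4/3}\lesssim s^{1/4}$. Pairing these with $[U]_\infty$ and $[U]_4$ respectively, we get $[U\otimes w]_1\lesssim1$. Therefore,
\begin{equation}\label{eq:Lone}
[u\otimes u-U\otimes U]_1\lesssim1,\qquad[\curl U\times U]_1\lesssim s^{-1/2}.
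\end{equation}

Now take the curl of \eqref{eq:mild}, and recall that $\curl\Div(b\otimes b)=\curl(\curl b\times b)$ for divergence free $b$. For $a\in\{1/8,1/4\}$ and $2a\leq t\leq1$ we obtain
\begin{equation}\label{eq:omegamild}
\omega(t)=h_a(t)-\int_a^t\curl e^{(t-s)\Delta}(\omega\times w+\omega\times U)(s)\,ds .
\end{equation}
Here $h_a$ collects $\curl U(t)$ and the contribution of $0<s<a$. By \eqref{eq:Lone}, $[h_a(t)]_1\lesssim1$.

Let us say that $g$ is \emph{of class $q$} on a time interval if $\int[g(s)]_q^q\,ds\lesssim1$ over that interval. The integral operator in \eqref{eq:omegamild} preserves each class, because $(t-s)^{-1/2}$ is integrable.

On $[1/8,1]$ the vorticity is of class $2$. So $\omega\times w$ is of class $1$ and $\omega\times U$ is of class $4/3$. Taking $a=1/8$, we see that on $[1/4,1]$ the vorticity is the sum of a field of class $1$ and a field of class $4/3$. It follows that $|\omega||U|$ is of class $1$ there. Taking $a=1/4$, we conclude that
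\begin{equation}\label{eq:average}
\int_{1/2}^1\int\big(|\omega|+|u||\omega|+|\nabla u|^2\big)\,\phi\,dx\,dt\lesssim\mu .
\end{equation}

To remove the time average we use the inequality behind \eqref{eq:constantin},
\begin{equation}\label{eq:kato}
\partial_t|\omega|+\Div(u|\omega|)-\Delta|\omega|\leq|\omega||\nabla u| .
\end{equation}
It holds in the sense of distributions whenever $u\in L^2_tH^1_x$ locally. Indeed, let $\omega_\nu$ be a spatial mollification of $\omega$ at scale $\nu$. By the commutator lemma of \cite{DL},
\[
(\partial_t+u\cdot\nabla-\Delta)\omega_\nu\to\omega\cdot\nabla u\qquad\mbox{in }L^1_{loc}\mbox{ as }\nu\to0 .
\]
Multiplying by $\omega_\nu(\nu^2+|\omega_\nu|^2)^{-1/2}$, using convexity, and letting $\nu\to0$ gives \eqref{eq:kato}.

We test \eqref{eq:kato} with $\phi$ times a cut-off in time. Since $|\nabla\phi|+|\Delta\phi|\lesssim\phi$, the bound \eqref{eq:average} justifies this and yields $\int|\omega(t)|\phi\,dx\lesssim\mu$ for almost every $t\in[3/4,1]$. By weak continuity, the same bound holds at $t=1$. This proves \eqref{eq:vort}.

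The bound on balls follows from $\mu\lesssim R$. If $\omega_0$ is finite, we let $R\to\infty$ in \eqref{eq:vort}. In that case $U(t)\in L^2$, because $(\sqrt t+|x|)^{-2}\in L^2(\R^3)$, and so $u(t)\in L^2$.

\emph{(Part (ii).)} If $\dist(x_0,\supp\omega_0)>K$, then $m(x_0,1)\lesssim1/K$ by Lemma \ref{lemma:measures}. The estimate \eqref{eq:tenthirds} was derived from \eqref{eq:main} and the formula for $p$, so it is available here. For large $K$ it shows that (F1) applies. The same is true at nearby points and times, so $(x_0,1)$ is regular.

By (F1), $\nabla^2u(1)$ is bounded on $B(x_0,1/4)$ by an absolute constant. By \eqref{eq:main} and Lemma \ref{lemma:linear}, $\|u(1)\|_{L^2(B(x_0,1))}\lesssim K^{-1/4}$. Interpolating between these two bounds gives the claim for large $K$.
\end{proof}

The last theorem applies, in particular, to the measures
\begin{equation}\label{eq:rays}
\omega_0=\sum_{j=1}^n\gamma_j\,e_j\,\mathcal H^1\big|_{\{se_j:\,s>0\}},\qquad\sum_{j=1}^n\gamma_j=0,
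\end{equation}
where the $e_j$ are distinct unit vectors and the circulations $\gamma_j$ are non-zero. The condition on their sum makes $\omega_0$ divergence free. The case $n=2$ is a filament with a corner of arbitrary angle.

\begin{theorem}\label{thrm:selfsimilar}
Let $u_0$ be admissible and homogeneous of degree $-1$.
\begin{itemize}
\item[(i)] The solution in Theorem \ref{thrm:existence} can be chosen of the form $u(x,t)=t^{-1/2}W(x/\sqrt t)$, where $W$ is smooth and bounded, with bounded derivatives of all orders.
\item[(ii)] If $\omega_0$ is given by \eqref{eq:rays}, then, for every $c_1>1$, there is a constant $K$ such that this solution satisfies, for all $t>0$,
\[
\Lambda_t\Big(\frac1{c_1}\|\omega(t)\|_\infty\Big)\subset\Big\{x:\dist(x,\supp\omega_0)\leq K\|\omega(t)\|_\infty^{-1/2}\Big\}.
\]
\end{itemize}
\end{theorem}

\begin{proof}
\emph{(Step 1: a fixed point.)} The fields $U$ and $V$ are self-similar, and $m(\lambda x_0,\lambda R)=\lambda m(x_0,R)$. Hence $v\mapsto\lambda v(\lambda\,\cdot)$ maps $\K(\lambda^2t)$ onto $\K(t)$.

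Fix $\epsilon>0$ and $\lambda>1$. Given $g\in\K(1)$, solve \eqref{eq:reg} with $u(1)=V(1)+g$, and define
\[
Sg=\lambda\,v(\lambda\,\cdot,\lambda^2).
\]
By Lemma \ref{lemma:main}, $S$ maps $\K(1)$ into itself. We regard $\K(1)$ as a subset of $L^2(\phi)$ with $\phi=\phi_{0,1}$. In this step constants may also depend on $\epsilon$ and $\lambda$.

We check that $S$ is continuous. For $1\leq t\leq\lambda^2$ and any unit cube $Q$, we have $\sup_Q|Jh|\lesssim\inf_Qe^{2\epsilon t\Delta}|h|$. Summing over cubes gives $\|Jh\otimes u\|_\phi\lesssim\|h\|_\phi\|u\|_Y$. By \eqref{eq:uY}, any two of our solutions $u$ and $\tilde u$ therefore satisfy
\[
\|Ju\otimes u-J\tilde u\otimes\tilde u\|_\phi\lesssim\|u-\tilde u\|_\phi .
\]
Duhamel's formula and Gronwall's inequality now show that $S$ is Lipschitz.

We check that the range of $S$ is relatively compact. The fields $u(1)$ and the tensors $Ju\otimes u$ are uniformly bounded in $Y$. Translation is continuous in $L^1$ for the kernels in Duhamel's formula, so $\|u(\cdot+y,\lambda^2)-u(\cdot,\lambda^2)\|_Y\to0$ as $y\to0$, uniformly in $g$. Furthermore, condition i. gives $\int_{|x|>\ell}|Sg|^2\phi\,dx\lesssim1/\ell$ for large $\ell$. The Riesz-Kolmogorov criterion applies.

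By Schauder's theorem, $S$ has a fixed point. Since \eqref{eq:reg} is scale-invariant, the corresponding solution extends to all $t>0$ in such a way that
\[
u(x,t)=\lambda u(\lambda x,\lambda^2t)\qquad\mbox{and}\qquad v(t)\in\K(t).
\]
We use these solutions in Steps 2 and 3 of the proof of Theorem \ref{thrm:existence}, with $\epsilon_n=t_n=1/n$ and $\lambda_n=2^{2^{-n}}$. The limit is invariant under every integer power of every $\lambda_n$. These numbers are dense in $(0,\infty)$, so the limit is self-similar.

\emph{(Step 2: smoothness and boundedness.)} As observed in \cite{Gr06}, a singular point of a self-similar solution generates a curve of singular points. This is excluded by (F2), so $W$ is smooth.

Suppose that $|W(x_k)|\to\infty$. Then $|x_k|\to\infty$, and we may assume that $x_k/|x_k|\to e$. The bounds \eqref{eq:main} and \eqref{eq:tenthirds} are uniform in $x_0$. By (F3), a subsequence of the translates $u_k(y,t)=u(x_k+y,t)$ converges to a suitable weak solution $u_\infty$. For $h\in\R$ and $\lambda_k=1+h/|x_k|$, self-similarity gives
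\[
u_k(y,t)=\lambda_k\,u_k\Big(\lambda_ky+h\frac{x_k}{|x_k|},\,\lambda_k^2t\Big).
\]
In the limit, $u_\infty(y+he,t)=u_\infty(y,t)$. The singular set of $u_\infty$ is thus a union of lines, and it is empty by (F2). By (F3), the values $u_k(0,1)=W(x_k)$ are bounded along the subsequence, which is a contradiction.

So $W$ is bounded. Its derivatives are bounded too, by the standard smoothing of bounded solutions of Duhamel's formula (cf. \cite{LR}). This proves (i).

For the data \eqref{eq:rays} we have $\|\omega(t)\|_\infty=\|\curl W\|_\infty/t$. Here $\curl W\neq0$, since $\omega(t)\to\omega_0$ in distributions. Part (ii) is then Theorem \ref{thrm:vorticity}(ii), with $\eta$ a small multiple of $\|\curl W\|_\infty/c_1$.
\end{proof}

\begin{remark}
Two limitations should be kept in mind. First, we prove no uniqueness. In particular, for a smooth closed curve we do not know that our solution agrees with the one in \cite{BGH} while the latter exists. Second, the estimates stop at the scale $\sqrt t$. The proof shows that viscosity keeps the energy released at small scales from accumulating as time runs forward from a filament. It does not prevent energy from concentrating again below that scale, and it is there that the regularity problem lies.
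\end{remark}

\end{document}
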